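\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fit}{Fit}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\title{Limit Points of Nilpotency Degrees of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The $k$th nilpotency degree of a finite group is the probability that $k+1$ random elements satisfy $[x_0,\ldots,x_k]=1$. For $k=1$ this is the commuting probability. Let $S_k$ be the set of all $k$th nilpotency degrees. We settle Joseph's three conjectures for every $k$: the limit points of $S_k$ are rational, $S_k$ is well-ordered by the opposite ordering, and $S_k\cup\{0\}$ is closed if and only if $k=1$. We also prove that a finite group whose $k$th nilpotency degree is bounded away from zero has a nilpotent subgroup of bounded index and bounded class.
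\end{abstract}

\section{Introduction}
For a finite group $G$ and an integer $k\geq1$, the $k$th nilpotency degree of $G$ is
\[P_k(G)=\frac{\abs{\{(x_0,\ldots,x_k)\in G^{k+1}:[x_0,\ldots,x_k]=1\}}}{\abs{G}^{k+1}},\]
where $[x,y]=x^{-1}y^{-1}xy$ and longer commutators are left-normed. Thus $P_1(G)$ is the commuting probability. For example, the dihedral group of order $2m$, with $m$ odd, has $k$th nilpotency degree $1-\frac{3}{2^{k+1}}(1-\frac1m)$, and these values decrease to a rational limit. Put
\[S_k=\{P_k(G):G\text{ a finite group}\}\subseteq(0,1].\]
Joseph \cite{joseph} made three conjectures about $S_1$, each of which makes sense for every $k$.

\begin{conjecture}[Joseph's conjectures for $S_k$]
\emph{(J1)} Every limit point of $S_k$ is rational. \emph{(J2)} $S_k$ is well-ordered by the opposite ordering. \emph{(J3)} $S_k\cup\{0\}$ is closed.
\end{conjecture}

For $k=1$, after partial results of Rusin \cite{rusin} and Hegarty \cite{hegarty}, Eberhard \cite{eberhard} proved J1 and J2, and Browning \cite{browning} proved J3. Browning's main theorem says that any sequence of finite groups with $P_1$ bounded away from zero has a subsequence along which $P_1$ converges from above to $P_1(H)$ for some finite group $H$.

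We know of no earlier proof or disproof of any of the three statements for any $k\geq2$. The closest results concern multilinear maps. Eberhard \cite{bias} showed that the biases of multilinear maps of abelian groups have algebraic limit points. Blatter, Draisma and Rupniewski \cite{bdr} showed that the analytic ranks of tensors of a given order over a given finite field are well-ordered.

Our main theorem decides all three conjectures for all $k$. For a word $w$, let $P_w(G)$ denote the probability that a random tuple of elements of $G$ satisfies $w=1$.

\begin{theorem}\label{thm:main}
Let $k\geq1$, and let $(G_i)_{i=1}^\infty$ be a sequence of finite groups with $P_k(G_i)$ bounded away from zero. Then there is a subsequence $(G_{n_i})_{i=1}^\infty$ with the following properties.
\begin{enumerate}
\item There is a rational number $\ell$ such that $P_k(G_{n_i})\to\ell$ and $P_k(G_{n_i})\geq\ell$.
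\item For every word $w$, the probabilities $P_w(G_{n_i})$ converge to a rational number.
\end{enumerate}
If $k=1$, then $\ell=P_k(H)$ for some finite group $H$. For every $k\geq2$, there is a sequence $(G_i)_{i=1}^\infty$ for which no such $H$ exists, whichever subsequence is chosen.
\end{theorem}

So J1 and J2 hold for every $k$, and J3 holds only for $k=1$. The existence of $H$ for $k=1$ is Browning's theorem, which we do not reprove. The second property adds to that theorem even when $k=1$. It cannot be strengthened to convergence from above: for $w=x^2$, the extraspecial $2$-groups of minus type give the values $\frac12-2^{-n-1}$.

The proofs for $k=1$ start from a theorem of Peter Neumann \cite{neumann} on groups with $P_1$ bounded away from zero. The problem of finding an analogue for $P_k$ was raised by Shalev \cite{shalev}, who solved it for groups with boundedly many generators, and by Martino, Tointon, Valiunas and Ventura \cite{mtvv}. Eberhard and Shumyatsky \cite{es} solved it for $k=2$ and left $k\geq3$ open. We prove the following for all $k$.

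\begin{theorem}\label{thm:structure}
For all $k\geq1$ and $\eps>0$ there are integers $B,c\geq1$ such that every finite group $G$ with $P_k(G)\geq\eps$ has a nilpotent normal subgroup of index at most $B$ and class at most $c$.
\end{theorem}

Our bound on the class depends on $\eps$. For $k=1$ and $k=2$, the sharper bounds $2$ and $4$ are proved in \cite{neumann} and \cite{es}.

Theorem \ref{thm:structure} is proved in Section \ref{sec:structure}. It turns word maps into polynomial maps, which we study in Section \ref{sec:rational}. Section \ref{sec:main} proves the two numbered properties of Theorem \ref{thm:main}, using the restriction theorem of \cite{bdr} for the inequality. Section \ref{sec:missing} disproves J3 for $k\geq2$.

Browning also showed that $S_1$ has order type $\omega^\omega$. This too is special to $k=1$.

\begin{theorem}\label{thm:order}
For $k\geq2$, the order type of $S_k$ under the opposite ordering is at least $\omega^{\omega^2}$.
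\end{theorem}

We do not determine the exact order type for $k\geq2$.

\section{Properties of the Nilpotency Degree}
All random choices are uniform, and $\E$ denotes an average. For $u\in G$, let $f_j^G(u)$ be the probability that $[u,x_1,\ldots,x_j]=1$. Then $f_0^G$ is the indicator function of the identity, and
\[f_{j+1}^G(u)=\E_{x\in G}f_j^G([u,x]),\qquad P_k(G)=\E_{u\in G}f_k^G(u).\]
We write $Z_j(G)$ and $\gamma_j(G)$ for the upper and lower central series, with $Z_1(G)=Z(G)$ and $\gamma_1(G)=G$. If $N$ is a finite nilpotent group, then $N_p$ is its Sylow $p$-subgroup and $N_{p'}$ is the product of its other Sylow subgroups.

\begin{proposition}\label{prop:basic}
Let $G$ and $H$ be finite groups.
\begin{enumerate}
\item $P_k(G\times H)=P_k(G)P_k(H)$, and $P_k(G/N)\geq P_k(G)$ for $N\trianglelefteq G$.
\item If $G$ is not nilpotent of class at most $k$, then $P_k(G)\leq1-2^{-k-1}$.
\item If $\Theta\subseteq G$ is nonempty, then $P_k(G)\leq\E_{s,t\in\Theta}f_k^G(s^{-1}t)$.
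\item If $H\leq G$, then $P_k(H)\geq P_k(G)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first property is clear. The second is a weak form of a known gap bound (see \cite{mtvv}). It holds because $x_0\notin Z_k(G)$ with probability at least $\frac12$, and if $u\notin Z_j(G)$ then $[u,x]\notin Z_{j-1}(G)$ with probability at least $\frac12$.

For an irreducible character $\chi$, Schur's lemma gives $\E_{x\in G}\chi([u,x])=\abs{\chi(u)}^2/\chi(1)$. By induction, each $f_j^G$ is a nonnegative combination of irreducible characters. The coefficient of the trivial character in $f_k^G$ is $P_k(G)$. If $\chi$ is afforded by a unitary representation $\rho$ and $M=\E_{t\in\Theta}\rho(t)$, then $\E_{s,t\in\Theta}\chi(s^{-1}t)=\operatorname{tr}(M^*M)\geq0$. This proves the third property.

Finally, let $u\in H\leq G$, and decompose $\chi|_H=\sum m_\psi\psi$ into irreducible characters. By Cauchy--Schwarz,
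\[\E_{x\in G}\chi([u,x])=\frac{\abs{\chi(u)}^2}{\chi(1)}\leq\sum_\psi m_\psi\frac{\abs{\psi(u)}^2}{\psi(1)}=\E_{x\in H}\chi([u,x]).\]
Hence $f_{j+1}^G(u)\leq\E_{x\in H}f_j^G([u,x])$, and by induction $f_j^G\leq f_j^H$ on $H$. Now apply the third property with $\Theta=H$.
\end{proof}

For normal subgroups, the fourth property is contained in \cite[Theorem 1.21]{mtvv}.

\section{A Structure Theorem}\label{sec:structure}
In this section $k$ and $\eps$ are fixed, and ``bounded'' means bounded in terms of $k$ and $\eps$.

\begin{lemma}\label{lem:socle}
There is a bounded number $B_0$ with the following property. If $V$ is a product of minimal normal subgroups of a finite group $X$ and $\E_{v\in V}f_k^X(v)\geq\eps$, then $[X:C_X(V)]\leq B_0$.
\end{lemma}
\begin{proof}
Write $V$ as a direct product of minimal normal subgroups. Choose factors $V_1,\ldots,V_m$ so that the subgroups $C_j=C_X(V_1\cdots V_j)$ decrease strictly from $C_0=X$ to $C_m=C_X(V)$. Let $v_j$ be the $V_j$-component of a random $v\in V$, and let $E_j$ be the event $[v_j,x_1,\ldots,x_k]=1$. Then $\Pr(E_1\cap\cdots\cap E_m)\geq\eps$.

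Condition on $v_1,\ldots,v_{j-1}$ and on the cosets $x_1C_{j-1},\ldots,x_kC_{j-1}$. This determines $E_1,\ldots,E_{j-1}$. The centralizer of $C_{j-1}$ in $V_j$ is normal in $X$ and is not $V_j$, so it is trivial. Hence each nontrivial element of $V_j$ commutes with at most half of any coset of $C_{j-1}$. The conditional probability of $E_j$ is therefore at most $1-2^{-k-1}$. So $\eps\leq(1-2^{-k-1})^m$, and $m$ is bounded.

Let $o_j$ be the least size of a conjugacy class of $X$ in $V_j\setminus\{1\}$. Then $\eps\leq\Pr(E_j)\leq(k+1)/o_j$, so $o_j$ is bounded. Such a class generates $V_j$, so $[X:C_X(V_j)]\leq o_j!$.
\end{proof}

\begin{lemma}\label{lem:fitting}
If $P_k(G)\geq\eps$, then the Fitting subgroup $\Fit(G)$ has index at most $B_0$.
\end{lemma}
\begin{proof}
Since $\Fit(G/\Phi(G))=\Fit(G)/\Phi(G)$, we may assume that $\Phi(G)=1$. Let $V$ be the socle of $G$, and let $A$ be the product of the abelian minimal normal subgroups. By a theorem of Gasch\"utz, $A$ has a complement $H$ in $G$. The subgroup $C_H(V)$ is normal in $G$ and contains no minimal normal subgroup, so it is trivial. Thus $C_G(V)=A\leq\Fit(G)$. Now apply Proposition \ref{prop:basic}.3 with $\Theta=V$, and Lemma \ref{lem:socle}.
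\end{proof}

For groups of prime power order we use the iterated FC-centers of an ultraproduct. For an earlier model-theoretic approach to this problem, see Palac\'in \cite{palacin}.

\begin{lemma}\label{lem:pgroup}
A group of prime power order with $P_k\geq\eps$ has a subgroup of bounded index and bounded class.
\end{lemma}
\begin{proof}
Suppose not. Choose groups $G_i$ of prime power order with $P_k(G_i)\geq\eps$ such that $G_i$ has no subgroup of index at most $i$ and class at most $i$. Let $G$ be their ultraproduct along a nonprincipal ultrafilter. By \L o\'s's theorem, it is enough to find a nilpotent internal subgroup of finite index in $G$.

Internal sets carry the translation-invariant, finitely additive limit of the normalized counting measures. We also use \emph{saturation}: any countable cover of an internal set by internal sets has a finite subcover. Call a countable union of internal sets \emph{$\sigma$-internal}. Applying saturation to its cosets shows that a $\sigma$-internal subgroup of finite index is internal. There is a prime $p$ such that every finite quotient of $G$ by an internal normal subgroup is a $p$-group. Indeed, either almost all $G_i$ belong to the same prime, or all such quotients are trivial.

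Put $F_0=1$, and let $F_{j+1}/F_j$ be the subgroup of elements of $G/F_j$ with finitely many conjugates. Each $F_j$ is $\sigma$-internal. For if $F_j$ is the increasing union of internal sets $Y_m$, then by saturation $u\in F_{j+1}$ if and only if, for some $m$, there are $g_1,\ldots,g_m$ such that every $x\in G$ satisfies $[u,xg_s]\in Y_m$ for some $s$.

Let $f_j$ be the ultralimit of the functions $f_j^{G_i}$. We claim that $f_j(u)>0$ implies $u\in F_j$. This is clear for $j=0$. If $f_{j+1}(u)>0$, then by induction the subgroup $\{x:[u,x]\in F_j\}$ contains an internal set of positive measure, so it has finite index. This proves the claim. In particular, $F_k$ contains an internal set of positive measure, so $F_k$ is internal and has finite index.

Now fix $1\leq j\leq k$, and let $A$ be a subgroup of $G/F_{j-1}$ generated by finitely many finite conjugacy classes. Then $C_G(A)$ is $\sigma$-internal of finite index, so $X=G/C_G(A)$ is a finite $p$-group. Say that $N\trianglelefteq G$ acts nilpotently on $A$ if $[A,N,\ldots,N]=1$. A product of two such subgroups acts nilpotently, as one sees by refining invariant series. So there is a largest one $N(A)$, and it contains $C_G(A)$. We claim that
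\begin{equation}\label{eq:NA}
[G:N(A)]\leq B_0.
\end{equation}
Let $Z$ be the center of $A$. Since $A/Z$ embeds in $X$, the group $G$ acts nilpotently on $A/Z$, and $Z$ is finitely generated. The group $G$ also acts nilpotently on the finite group $Z_p$ of $p$-elements of $Z$. Put $\bar Z=Z/Z_p$. Choose a squarefree $m>1$ that is prime to $p$ and divisible by every prime dividing the order of the torsion subgroup of $\bar Z$. Put $V=Z/Z^m=\bar Z/\bar Z^m$. An element of $X$ that acts trivially on $V$ acts trivially on every $\bar Z/\bar Z^{m^n}$ by coprimality, and hence on $\bar Z$. Thus $C_G(V)\leq N(A)$.

Let $\Theta\subseteq G$ be a finite set of representatives for the elements of the section $V$. Proposition \ref{prop:basic}.3 passes to the ultralimit and gives
\[\eps\leq\E_{s,t\in\Theta}f_k(s^{-1}t)\leq\Pr_{v\in V,\ x_1,\ldots,x_k\in X}\big([v,x_1,\ldots,x_k]=1\big).\]
By Maschke's theorem, $V$ is a product of minimal normal subgroups of $V\rtimes X$. Lemma \ref{lem:socle} now proves (\ref{eq:NA}).

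Choose $A$ with $[G:N(A)]$ as large as possible, and put $N^{(j)}=N(A)$. For any other choice $\tilde A$ we have $N(A\tilde A)\leq N(A)\cap N(\tilde A)$, so $N^{(j)}$ acts nilpotently on $\tilde A$ as well. Also, $N^{(j)}$ is a finite union of cosets of $C_G(A)$, so it is internal.

Put $N=F_k\cap N^{(1)}\cap\cdots\cap N^{(k)}$, and let $Y$ be an internal subset of $F_j$. For each $y\in Y$ there is an $n$ such that $[y,g_1,\ldots,g_n]\in F_{j-1}$ for all $g_1,\ldots,g_n\in N$. For fixed $n$, this condition on $y$ is $\sigma$-internal, by saturation. By saturation again, one $n$ works for all $y\in Y$. The resulting commutators form an internal subset of $F_{j-1}$. Starting from $Y=N$ and repeating this $k$ times shows that $N$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Proposition \ref{prop:basic}, the group $\Fit(G)$ and all of its Sylow subgroups have $P_k\geq\eps$, and only boundedly many of these Sylow subgroups have class greater than $k$. Apply Lemma \ref{lem:pgroup} to each of those. This gives a subgroup of $\Fit(G)$ of bounded index and bounded class. By Lemma \ref{lem:fitting}, its normal core in $G$ has bounded index.
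\end{proof}

\section{A Rationality Result}\label{sec:rational}
Let $A$ and $N$ be finite nilpotent groups, and let
\[N=N_{(0)}=N_{(1)}\geq N_{(2)}\geq\cdots\geq N_{(c+1)}=1\]
be a filtration, meaning that $[N_{(i)},N_{(j)}]\leq N_{(i+j)}$. For $\phi\colon A\to N$, put $\partial_a\phi(x)=\phi(ax)\phi(x)^{-1}$. We call $\phi$ a \emph{polynomial map of degree at most $c$} if all of its $j$-fold derivatives take values in $N_{(j)}$, for every $j$. Homomorphisms and constants are polynomial maps. By the Lazard--Leibman theorem (\cite{leibman}; see also \cite[Section 6]{gt}), the polynomial maps for a given filtration form a group under pointwise multiplication.

For a function $g$ from $A$ to an additive group, put $\Delta_ag(x)=g(ax)-g(x)$. We say that $g$ has degree at most $d$ if all of its $(d+1)$-fold differences vanish. In that case,
\begin{equation}\label{eq:period}
\Delta_{a^m}g=0\quad\text{implies}\quad m^d\Delta_ag=0.
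\end{equation}
Indeed, in $\Z[t]/(t^m-1)$ the element $m(t-1)$ is a multiple of $(t-1)^2$, so $m^d(t-1)$ is a multiple of $(t-1)^{d+1}$.

\begin{lemma}\label{lem:order}
Let $\phi\colon A\to N$ be a polynomial map of degree at most $c$.
\begin{enumerate}
\item If $\Pr(\phi\neq1)<2^{-c-1}$, then $\phi$ is identically $1$.
\item If $\Pr(\phi=1)\geq\eta>0$, then $\phi^e$ is identically $1$ for a positive integer $e=e(c,\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $x$ and choose $a_0,\ldots,a_c$ at random. The relation $\partial_{a_0}\cdots\partial_{a_c}\phi(x)=1$ expresses $\phi(x)$ in terms of the values of $\phi$ at $2^{c+1}-1$ points, each uniformly distributed. This proves the first statement.

For the second, we first treat an additive function $g$ of degree at most $d$ with $\Pr(g=0)\geq\eta$, by induction on $d$. The case $d=0$ is clear. For $d>0$ we have $\E_a\Pr(\Delta_ag=0)\geq\eta^2$. So $\Pr(\Delta_ag=0)\geq\eta^2/2$ for a proportion at least $\eta^2/2$ of all $a$. By induction, these $a$ satisfy $e_1\Delta_ag=0$ for some $e_1=e_1(d,\eta)$. The solutions $a$ of this last equation form a subgroup of index at most $2/\eta^2$, which contains all $m$th powers for $m=\lfloor2/\eta^2\rfloor!$. By (\ref{eq:period}), the function $m^de_1g$ is constant, and hence zero.

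In general, suppose that some power of $\phi$ takes values in $N_{(j)}$. Reducing it modulo $N_{(j+1)}$ gives a function of degree at most $c$ into an abelian group, which vanishes with probability at least $\eta$. So a further bounded power takes values in $N_{(j+1)}$. Repeat this $c$ times.
\end{proof}

Let $T_e(N)$ denote the subgroup generated by the elements of $N$ whose order divides $e$. Each lower central factor of $T_e(N)$ has exponent dividing $e$, so $T_e(N)$ has exponent dividing $e^c$.

\begin{lemma}\label{lem:linearize}
Let $N$ be a $p$-group with a filtration as above, and put $T=T_e(N)$. There is a finite $\F_p$-vector space $W$ and a map $\iota\colon T\to W$ with $\iota^{-1}(0)=\{1\}$ such that, for every polynomial map $\phi\colon A\to N$ with $\phi^e=1$, the function $\iota\circ\phi$ has degree at most $d=d(c,e)$.
\end{lemma}
\begin{proof}
Let $I$ be the augmentation ideal of $\F_p[T]$, and put $D=ce^c+1$. The Jennings--Lazard formula \cite[Chapters 11 and 12]{ddms} gives
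\[T\cap(1+I^D)=\prod_{ip^j\geq D}\gamma_i(T)^{p^j}=1.\]
Put $W=\F_p[T]/I^D$ and $\iota(t)=t-1$. Let $W_0=W$. For $j\geq1$, let $W_j$ be spanned by the products $(t_1-1)\cdots(t_m-1)$ with $t_s\in T\cap N_{(j_s)}$, $1\leq j_s\leq c$ and $\sum j_s\geq j$. Then $W_iW_j\subseteq W_{i+j}$ and $W_{cD}=0$.

We claim that if $\psi$ is an $i$-fold derivative of $\phi$, with $i\geq0$, then every $j$-fold difference of $\psi-1$ takes values in $W_{i+j}$. This is clear for $j=0$. For $j>0$, write the first difference as $\Delta_a(\psi-1)=(\partial_a\psi-1)\psi$, and apply the rule
\[\Delta(gh)=(\Delta g)h+g(\Delta h)+(\Delta g)(\Delta h)\]
$j-1$ times. Each resulting term is an $s$-fold difference of $\partial_a\psi-1$ times an $s'$-fold difference of $\psi$, where $s,s'\leq j-1\leq s+s'$. By induction on $j$, it takes values in $W_{i+1+s}W_{s'}\subseteq W_{i+j}$. This proves the claim, and we can take $d=cD$.
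\end{proof}

Next we put coordinates on the domain. Let $A$ be a $p$-group, and let $I$ be the augmentation ideal of $\F_p[A]$. Call a map $\tau\colon\F_p^n\to A$ \emph{tame} if in $\F_p[A]$ it has the form $\tau(u)=\sum_\nu u^\nu b_\nu$, where $u^\nu$ runs over finitely many monomials and $b_\nu\in I^{\deg u^\nu}$. Constants are tame, and tameness is preserved by pointwise products and by homomorphisms.

\begin{lemma}\label{lem:tame}
Let $A$ be a group of order $p^n$. There is a tame bijection $\sigma\colon\F_p^n\to A$ with $\sigma(0)=1$. If $\tau$ is tame and $g$ is a function of degree at most $d$ from $A$ to an $\F_p$-vector space, then $g\circ\tau$ is an ordinary polynomial map of degree at most $d$.
\end{lemma}
\begin{proof}
Choose $a_1,\ldots,a_n$ generating the factors of a composition series, and put $\sigma(u)=a_1^{u_1}\cdots a_n^{u_n}$, with $0\leq u_s<p$. This is a bijection. It is tame because $a^u=\sum_{j<p}\binom uj(a-1)^j$. The last statement holds because the linear extension of $g$ vanishes on $I^{d+1}$.
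\end{proof}

We will use the following theorem of Kaufman and Lovett.

\begin{theorem}[\cite{kl}]\label{thm:kl}
For each prime $p$, integer $d\geq1$ and $\delta>0$, there is an $m$ with the following property. Every polynomial $g\colon\F_p^n\to\F_p$ of degree at most $d$ with $\lvert\E_u\exp(2\pi ig(u)/p)\rvert\geq\delta$ is a function of $m$ polynomials of degree at most $d-1$.
\end{theorem}

The induction in the next lemma follows the one used in \cite{bias} to prove algebraicity. We work with probabilities instead of character sums, which avoids roots of unity.

\begin{lemma}\label{lem:field}
Let $g_i\colon\F_p^{n_i}\to\F_p^{m_i}$ be ordinary polynomial maps of degree at most $d$. If $\Pr(g_i=0)$ converges, then its limit lies in $\Z[1/p]$.
\end{lemma}
\begin{proof}
For any function $g\colon\F_p^n\to\F_p^m$ we have
\begin{equation}\label{eq:scalar}
\Pr(g=0)=\E_{\xi\in\F_p^m}\big(\Pr(\xi\cdot g=0)-\Pr(\xi\cdot g=1)\big).
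\end{equation}
Regarding $\xi$ as additional variables reduces us to the case $m_i=1$, with $d+1$ in place of $d$.

We prove the case $m_i=1$ by induction on $d$, the case $d=0$ being clear. If the distribution of $g_i$ tends to the uniform distribution, then the limit is $1/p$. Otherwise, Theorem \ref{thm:kl} applies to a nonzero multiple of $g_i$ along a subsequence. So we may assume that $g_i=\Gamma\circ h_i$, where $\Gamma\colon\F_p^m\to\F_p$ is fixed and $h_i$ has degree at most $d-1$. Apply (\ref{eq:scalar}) to $h_i-y$ for each $y\in\Gamma^{-1}(0)$. This writes $\Pr(g_i=0)$ as a fixed $\Z[1/p]$-linear combination of vanishing probabilities of scalar polynomials of degree at most $d-1$. Pass to a subsequence along which all of these converge.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $\phi_i\colon A_i\to N_i$ be polynomial maps of degree at most $c$ between finite nilpotent groups, and suppose that $\Pr(\phi_i=1)\to\lambda$. Then $\lambda$ is rational. If the $p$-component of $\phi_i$ is trivial for infinitely many $i$, then $p$ does not divide the denominator of $\lambda$.
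\end{proposition}
\begin{proof}
We may assume that $\lambda>0$. By Lemma \ref{lem:order}, there is an $e$ such that $\phi_i^e=1$ for all large $i$. For each prime $p\mid e$, let $g_{i,p}$ be the function obtained by applying Lemma \ref{lem:linearize} to the $p$-component of $\phi_i$. By (\ref{eq:period}), $g_{i,p}(x)$ depends only on the $p$-component of $x$. Hence
\[\Pr(\phi_i=1)=\prod_{p\mid e}\Pr(g_{i,p}=0).\]
By Lemmas \ref{lem:tame} and \ref{lem:field}, every subsequential limit of the factor at $p$ lies in $\Z[1/p]$. This factor equals $1$ when the $p$-component of $\phi_i$ is trivial.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}
Let $Q$ be a finite group. A \emph{$Q$-group} is a finite group $G$ together with a surjection $G\to Q$. The kernel of this surjection is the \emph{kernel} of $G$, and a \emph{$Q$-subgroup} is a subgroup that maps onto $Q$. The \emph{pattern} of a tuple in $G^n$ is its image in $Q^n$. For a word $w$ in $n$ variables, let $P_w(G;q)$ be the probability that $w=1$ on a random tuple with pattern $q$. This is zero unless $w(q)=1$. Writing $\times_Q$ for the fiber product, we have
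\[P_w(G)=\E_{q\in Q^n}P_w(G;q),\qquad P_w(G\times_QH;q)=P_w(G;q)P_w(H;q).\]

Suppose that the kernel $N$ is nilpotent of class at most $c$. Then $G$ is the fiber product of the $Q$-groups $G^{(p)}=G/N_{p'}$. If $w(q)=1$ and $(g_1,\ldots,g_n)$ has pattern $q$, then the map
\begin{equation}\label{eq:wordmap}
N^n\to N,\qquad(y_1,\ldots,y_n)\mapsto w(y_1g_1,\ldots,y_ng_n)
\end{equation}
is a pointwise product of homomorphisms, their inverses, and a constant. So it is a polynomial map of degree at most $c$ for the lower central series of $N$.

Now let $(G_i)_{i=1}^\infty$ be as in Theorem \ref{thm:main}. By Theorem \ref{thm:structure}, we may pass to a subsequence and assume that the $G_i$ are $Q$-groups for a fixed $Q$, with nilpotent kernels $N_i$ of class at most $c$. By a diagonal argument, we may assume that $P_w(G_i;q)$ converges for every word $w$ and every pattern $q$. The limits are rational by Proposition \ref{prop:rational}. This proves the second property, and shows that $P_k(G_i)$ has a rational limit $\ell$. It remains to find a subsequence with $P_k(G_i)\geq\ell$.

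From now on, $w$ denotes the word $[x_0,\ldots,x_k]$.

\subsection{Reduction to Values of Bounded Order}
We may assume that, for each pattern $q$, the largest order of a value of $w$ on tuples in $G_i^{k+1}$ with pattern $q$ either is bounded or tends to infinity. Let $\Omega$ be the set of patterns $q$ for which $w(q)=1$ and these orders are bounded. Let $e$ be a common multiple of the orders that occur for $q\in\Omega$. For any $Q$-group $G$, put
\[R(G)=\frac1{\abs{Q}^{k+1}}\sum_{q\in\Omega}P_w(G;q).\]
By Lemma \ref{lem:order}, we have $P_w(G_i;q)\to0$ for $q\notin\Omega$. Therefore
\begin{equation}\label{eq:R}
P_k(G_i)\geq R(G_i)\quad\text{and}\quad R(G_i)\to\ell.
\end{equation}

\begin{lemma}\label{lem:monotone}
If $H$ is a $Q$-subgroup of a $Q$-group $G$, then $R(H)\geq R(G)$.
\end{lemma}
\begin{proof}
Put $L_i=G_i/T_e(N_i)$. For $q\in\Omega$ we have $P_w(L_i;q)=1$. For $q\notin\Omega$ we have $P_w(L_i;q)\to0$ by Lemma \ref{lem:order}, since $T_e(N_i)$ has exponent dividing $e^c$. Thus Proposition \ref{prop:basic}.4 gives
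\[R(H)=\lim_{i\to\infty}P_k(H\times_QL_i)\geq\lim_{i\to\infty}P_k(G\times_QL_i)=R(G).\qedhere\]
\end{proof}

\subsection{Applying the Restriction Theorem}
We need the following case of the restriction theorem of Blatter, Draisma and Rupniewski.

\begin{theorem}[Section 1.6 of \cite{bdr}]\label{thm:bdr}
Fix a prime $p$, integers $m$ and $d$, and a finite set $\Lambda$. For each $i\geq1$, let $U_i$ and $W_i$ be finite $\F_p$-vector spaces, and let $\Psi_{i,\lambda}\colon U_i^m\to W_i$, for $\lambda\in\Lambda$, be ordinary polynomial maps of degree at most $d$. Then there exist $i<j$ and linear maps $\xi\colon U_i\to U_j$ and $\zeta\colon W_j\to W_i$ such that
\[\Psi_{i,\lambda}(u_1,\ldots,u_m)=\zeta\,\Psi_{j,\lambda}(\xi u_1,\ldots,\xi u_m)\qquad\text{for all }\lambda\in\Lambda\text{ and }u_1,\ldots,u_m\in U_i.\]
\end{theorem}

This is the multivariate form of their theorem, applied to the polynomial functor of $(U^*,W)$ whose elements are such families of maps. By Ramsey's theorem, there is an infinite subsequence in which the conclusion holds for all pairs $i<j$.

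\begin{lemma}\label{lem:chain}
Fix a prime $p$. After passing to a subsequence, for all $i<j$ the group $G_j^{(p)}$ has a $Q$-subgroup $H$ such that $P_w(H;q)\leq P_w(G_i^{(p)};q)$ for every $q\in\Omega$.
\end{lemma}
\begin{proof}
To lighten notation, we write $G_i$ for $G_i^{(p)}$ in this proof, so that $N_i$ is a $p$-group. Choose a set-theoretic section $s_i\colon Q\to G_i$ with $s_i(1)=1$. Choose $\iota_i\colon T_e(N_i)\to W_i$ as in Lemma \ref{lem:linearize}, and $\sigma_i\colon U_i\to N_i$ as in Lemma \ref{lem:tame}. For $q\in\Omega$, the function
\[g_{i,q}\colon N_i^{k+1}\to W_i,\qquad g_{i,q}(y)=\iota_i\big(w(y_0s_i(q_0),\ldots,y_ks_i(q_k))\big)\]
has degree at most $d=d(c,e)$.

For a triple $\nu=(m,r,r')$ with $0\leq m\leq k$ and $r,r'\in Q$, let $\tau_{i,\nu}(u)\in N_i^{k+1}$ have $m$th coordinate
\[s_i(r)\,\sigma_i(u)\,s_i(r')\,s_i(rr')^{-1}\]
and all other coordinates trivial. This coordinate is a conjugate of $\sigma_i(u)$ times a constant, so $\tau_{i,\nu}$ is tame. By Lemma \ref{lem:tame}, the maps
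\[(u_1,\ldots,u_d)\mapsto g_{i,q}\big(\tau_{i,\nu_1}(u_1)\cdots\tau_{i,\nu_d}(u_d)\big)\]
are ordinary polynomial maps $U_i^d\to W_i$ of degree at most $d$. They are indexed by a finite set that does not depend on $i$. Apply Theorem \ref{thm:bdr} to them and pass to the resulting subsequence. Fix $i<j$, with corresponding linear maps $\xi$ and $\zeta$.

Let $\hat H\leq G_i\times_QG_j$ be generated by the pairs
\[\big(\sigma_i(u)s_i(r),\ \sigma_j(\xi u)s_j(r)\big)\qquad(u\in U_i,\ r\in Q).\]
Then $\hat H$ projects onto $G_i$. Let $H$ be its projection to $G_j$, and let $M\leq N_i\times N_j$ be the kernel of $\hat H\to Q$. The pairs $(s_i(r),s_j(r))$ form a transversal for $M$ in $\hat H$. By Schreier's lemma, $M^{k+1}$ is generated by the pairs $(\tau_{i,\nu}(u),\tau_{j,\nu}(\xi u))$. The identity is one of these generators.

For $q\in\Omega$, consider the function $(y,y')\mapsto g_{i,q}(y)-\zeta g_{j,q}(y')$ on $M^{k+1}$. It has degree at most $d$. By the choice of $\xi$ and $\zeta$, it vanishes on all products of at most $d$ generators. Since its $(d+1)$-fold differences vanish, its value on a longer product is an integer combination of its values on shorter products. So it is identically zero.

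It follows that for any tuple in $\hat H^{k+1}$ with pattern $q$, if $w=1$ on its projection to $H$, then $w=1$ on its projection to $G_i$. Both projections of a random such tuple are uniformly distributed among the tuples with pattern $q$. This proves the lemma.
\end{proof}

Apply Lemma \ref{lem:chain} to each prime dividing $e$ in turn. For the other primes, $P_w(G_i^{(p)};q)=1$ for all $q\in\Omega$. Given $i<j$, take the fiber product of the subgroups given by the lemma for $p\mid e$ and the groups $G_j^{(p)}$ for $p\nmid e$. This is a $Q$-subgroup $H$ of $G_j$ with $R(H)\leq R(G_i)$. By Lemma \ref{lem:monotone},
\[R(G_i)\geq R(H)\geq R(G_j).\]
So $R(G_i)$ is nonincreasing, and (\ref{eq:R}) gives $P_k(G_i)\geq\ell$. This proves the first property in Theorem \ref{thm:main}. If $k=1$, then $\ell\in S_1$ by \cite{browning}.

\section{Missing Limit Points}\label{sec:missing}
We complete the proof of Theorem \ref{thm:main} by showing that, for $k\geq2$, some positive limit point of $S_k$ does not lie in $S_k$. Fix $k\geq2$, and put
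\[a=1-\frac3{2^k}\geq\frac14,\qquad b=\frac3{2^{k+1}}.\]

\subsection{Groups of Dihedral Type}
Let $G_0$ be a subgroup of index $2$ in a finite group $G$. Call a tuple $(x_0,\ldots,x_{k-1})$ \emph{active} if $x_0$ and $x_1$ do not both lie in $G_0$ and none of $x_2,\ldots,x_{k-1}$ lies in $G_0$. The proportion of active tuples is $1-a=2b$. We say that $G$ has \emph{dihedral type} if $G_0$ can be chosen so that $[x_0,\ldots,x_{k-1}]$ is central for every tuple that is not active.

For such a group, put $Z=Z(G)$, $K=\gamma_k(G)$ and $V=KZ/Z$. Commutators with elements of $V$ are computed in $G$, using any representatives. Put
\[\alpha=\Pr_{v\in V,\ x\in G_0}([v,x]=1),\qquad\beta=\Pr_{v\in V,\ x\notin G_0}([v,x]=1).\]

\begin{lemma}\label{lem:dihedral}
Let $G$ have dihedral type. Then $K$ is nilpotent, $V$ is abelian, and the following hold.
\begin{enumerate}
\item $P_k(G)=a+b(\alpha+\beta)$.
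\item Commutation defines a bimultiplicative map $V\times G_0/G_0'\to Z$. If $\alpha_p$ is the probability that its $p$-component is trivial, then $\alpha=\prod_p\alpha_p$. For odd $p$ we have $\alpha_p=P_1(K_p)$.
\item $\beta\abs{V_{2'}}$ lies in $\Z[1/2]\cap(0,1]$.
\item Either $\alpha_2\leq\frac34$, or $\alpha_2=1$ and $1/\beta$ is an integer.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Z_j=Z_j(G)$. Put $A_0=G_0$, and $A_j=\gamma_{j+1}(G)\leq G_0$ for $j\geq1$. The definition of dihedral type gives
\begin{equation}\label{eq:Aj}
[A_j,G_0]\leq Z_{k-1-j}\qquad(0\leq j\leq k-2).
\end{equation}
Fix $t\notin G_0$. We have $[uv,t]=[u,t]^v[v,t]$ and $[u,gt]=[u,t][u,g]^t$. So by (\ref{eq:Aj}), the map $u\mapsto[u,t]$ is a homomorphism
\[\theta_j\colon A_j\to A_{j+1}Z_{k-1-j}/Z_{k-1-j}\]
that does not depend on $t$. It is surjective because $A_{j+1}=[A_j,G]$. For $j\geq1$, the element $\theta_j(u)$ depends only on $u$ modulo $Z_{k-j}$.

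For $g\in G_0$, the commutators $[g,t]$, $[t,g]$ and $[gt,t]$ reduce to $\theta_0(g)$, $\theta_0(g)^{-1}$ and $\theta_0(g)^t$. Hence, for a random active tuple, $[x_0,x_1]$ is uniformly distributed in $A_1Z_{k-1}/Z_{k-1}$. Applying $\theta_1,\ldots,\theta_{k-2}$ shows that $[x_0,\ldots,x_{k-1}]$ is uniformly distributed in $V$. This proves the first statement.

Since $K\leq A_{k-2}$, we have $[K,G_0]\leq Z$. So $K$ is nilpotent, $V$ is abelian, commutation is bimultiplicative on $V\times G_0$, and $\alpha=\prod_p\alpha_p$. For $u\in A_{k-2}$ we have $[u,t][u,t]^t=[u,t^2]\in Z$, so $t$ inverts $V$.

For $v\in V$, let $h_v\colon G_0\to Z$ be the homomorphism $g\mapsto[v,g]$. As $t$ inverts $V$, we have $h_v(g^t)=h_v(g)^{-1}$. Thus $h_v$ sends the element $[g,t,\ldots,t]\in K$, with $k-1$ entries $t$, to $h_v(g)^{(-2)^{k-1}}$. If $v$ has odd order, it follows that $h_v(K)=h_v(G_0)$. This gives $\alpha_p=P_1(K_p)$ for odd $p$.

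If $v$ commutes with some $x\notin G_0$, then $v=v^{-1}$, so $v\in V_2$. The proportion of such $x$ is then $1/\abs{h_v(G_0)}$, a power of $\frac12$. This proves the third statement.

Finally, the elements $v\in V_2$ for which $h_v$ is trivial form a subgroup. If this subgroup is proper, then $\alpha_2\leq\frac34$. Otherwise $\alpha_2=1$, and $1/\beta$ is the index in $V$ of the subgroup $\{v\in V_2:[v,t]=1\}$.
\end{proof}

For an odd prime $p$, let $E_{p,n}$ be the extraspecial group of order $p^{2n+1}$ and exponent $p$. It has commuting probability
\[P_1(E_{p,n})=\frac{p^{2n}+p-1}{p^{2n+1}}.\]

\begin{lemma}\label{lem:example}
If $E$ is a direct product of groups $E_{p,n}$, then $a+bP_1(E)$ is a limit point of $S_k$.
\end{lemma}
\begin{proof}
For odd $m$, let $G_0=E\times C_m$, where $C_m$ is cyclic of order $m$. This group has an automorphism $t$ of order $2$ that centralizes $E'$ and inverts $G_0/E'$. The group $G=G_0\rtimes\langle t\rangle$ has center $E'$ and has dihedral type, with $V=G_0/E'$. So $P_k(G)=a+b(P_1(E)+1/\abs V)$. Now let $m\to\infty$.
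\end{proof}

\subsection{A Dichotomy}
Let $B$ and $c$ be given by Theorem \ref{thm:structure} with $\eps=\frac14$. Then every group with $P_k(G)>a$ is a $Q$-group with $\abs Q\leq B$, whose kernel $N$ is nilpotent of class at most $c$. With $e(c,\eta)$ as in Lemma \ref{lem:order}, put
\[\eta=2^{-c-k}B^{-k-1},\qquad p_0=\max\{3,B,e(c,\eta)\}.\]

\begin{lemma}\label{lem:dichotomy}
Suppose that $P_k(G)>a$ and that $G$ does not have dihedral type. Then for every prime $p>p_0$ and every pattern $q$, the probability $P_w(G^{(p)};q)$ is either zero or a power of $1/p$.
\end{lemma}
\begin{proof}
By the Schur--Zassenhaus theorem, $G^{(p)}=N_p\rtimes Q$. By Lemma \ref{lem:order}, $P_w(G^{(p)};q)$ is either equal to $1$ or less than $\eta$.

Suppose first that $M=[N_p,Q]$ is central in $N_p$. By coprimality, $G^{(p)}=C\times(M\rtimes Q)$, where $C=C_{N_p}(Q)$. Since $P_k(C)>a>\eta$, Lemma \ref{lem:order} shows that $w$ is trivial on $C$. In $M\rtimes Q$, the map (\ref{eq:wordmap}) is a homomorphism of $p$-groups, taking the lifts in $Q$. The conclusion follows.

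Now suppose that $Q$ acts nontrivially on $N_p/Z(N_p)$. We will show that $G$ has dihedral type. Call a pattern $q\in Q^k$ \emph{visible} if some value of $[x_0,\ldots,x_{k-1}]$ in $G^{(p)}$ with pattern $q$ fails to centralize $N_p$. Such a value cannot commute with a whole coset of $N_p$. So $P_w(G;(q,r))<\eta$ for all visible $q$ and all $r\in Q$. If $\mu$ is the proportion of visible patterns, then
\begin{equation}\label{eq:visible}
a<P_k(G)\leq1-\mu+\eta-\frac1{\abs Q^{k+1}}\sum_{q\text{ not visible}}\ \sum_{r\in Q}\big(1-P_w(G;(q,r))\big).
\end{equation}

We next bound $\mu$ from below. By coprimality, $Q$ acts nontrivially on some chief factor $U$ of $G^{(p)}$ between $Z(N_p)$ and $N_p$. Put $\bar Q=Q/C_Q(U)$ and $m=\lvert\bar Q\rvert\geq2$. The centralizer of $N_p$ in $G^{(p)}$ is $Z(N_p)C_Q(N_p)$. Hence $q$ is visible whenever $[x_0,\ldots,x_{k-1}]$ takes a nontrivial value in the section $U\rtimes\bar Q$ on the image of $q$.

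In $U\rtimes\bar Q$, the word $[x_0,x_1]$ takes a nontrivial value on every pattern except $(1,1)$. Suppose that a nontrivial element $u$ commutes with a whole coset $Ur$. Then $u$ centralizes $U$, so $u\in U$, and $r$ lies in the stabilizer of $u$, a proper subgroup of $\bar Q$. Thus a pattern with a nontrivial value retains one when it is extended by any $r$ outside some proper subgroup of $\bar Q$. It follows that
\[\mu\geq(1-m^{-2})2^{2-k}\geq1-a,\]
and the second inequality is strict unless $m=2$. If $m=2$, the same argument shows that every tuple that is active for the preimage $G_0$ of $C_Q(U)$ has a visible pattern.

If $\mu>1-a$, then $\mu\geq1-a+(2B)^{-k}\geq1-a+\eta$, which contradicts (\ref{eq:visible}). So $m=2$, and the visible patterns are exactly those of the active tuples. By (\ref{eq:visible}) again, $1-P_w(G;(q,r))<\eta B^{k+1}\leq2^{-c-1}$ whenever $q$ is not visible. By Lemma \ref{lem:order}, $w$ is identically trivial in $G$ on all such patterns $(q,r)$. So $G$ has dihedral type.
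\end{proof}

\subsection{Counting Denominators}
Put $J=B^{k+1}$, and choose distinct primes $p_1,\ldots,p_J>p_0$ with $\prod_j(1+1/p_j)<\frac43$. Let $\mathcal N$ be the set of positive multiples of $\prod_j(p_j-1)$. For $n\in(\mathcal N\cup\{\infty\})^J$, put
\[x(n)=\prod_{j=1}^J\frac{p_j^{2n_j}+p_j-1}{p_j^{2n_j+1}},\qquad\ell(n)=a+bx(n),\]
where the $j$th factor means $1/p_j$ if $n_j=\infty$. The numerator of the $j$th factor is congruent to $p_j$ modulo $p_i$ for $i\neq j$, so there is no cancellation. Thus the exact power of $p_j$ in the denominators of $x(n)$ and $\ell(n)$ is $p_j^{2n_j+1}$, or $p_j$ if $n_j=\infty$.

By Lemma \ref{lem:example}, $\ell(n)$ is a limit point of $S_k$ for every $n\in\mathcal N^J$. Suppose, for a contradiction, that for every $n\in\mathcal N^J$ there is a finite group $G(n)$ with $P_k(G(n))=\ell(n)$.

\begin{lemma}\label{lem:notdihedral}
For fixed $n_1,\ldots,n_{J-1}\in\mathcal N$, the group $G(n)$ has dihedral type for only finitely many $n_J$.
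\end{lemma}
\begin{proof}
Otherwise, let $n_J\to\infty$ through such values. In the notation of Lemma \ref{lem:dihedral}, we have $x(n)=\alpha+\beta$. The power of $p_J$ in the denominator of $\alpha+\beta$ divides $\abs{V_{p_J}}^2$. So $\abs{V_{p_J}}\to\infty$, and hence $\beta\to0$. Thus $\alpha$ converges to $x^*=x(n_1,\ldots,n_{J-1},\infty)$, whose denominator is divisible by every $p_j$.

A bimultiplicative map of abelian groups is a polynomial map of degree at most $2$. So Proposition \ref{prop:rational} shows that $\alpha_{p_j}\neq1$ for every $j$, once $n_J$ is large. Each $K_{p_j}$ is then nonabelian, so its center has index at least $p_j^2$, and
\[\alpha_{p_j}=P_1(K_{p_j})\leq\frac1{p_j^2}+\left(1-\frac1{p_j^2}\right)\frac1{p_j}<\frac1{p_j}\left(1+\frac1{p_j}\right).\]
Since $x^*\geq\prod_j1/p_j$, the choice of primes forces $\alpha_2>\frac34$ for large $n_J$. By Lemma \ref{lem:dihedral}, $\alpha_2=1$ and
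\[x(n)-P_1(K_{2'})=\beta=\frac1M\]
for some integer $M$. A group of odd order has an odd number of conjugacy classes. So both terms on the left are quotients of odd integers, and their difference has even numerator in lowest terms. This is a contradiction.
\end{proof}

Let $\mathcal C$ be the closure of the set of numbers $\abs Q^{-k-1}P_w(H;q)$, where $\abs Q\leq B$ and $H$ is a $Q$-group whose kernel is nilpotent of class at most $c$ and has order prime to $p_1\cdots p_J$. This set is compact. By Proposition \ref{prop:rational}, it consists of rational numbers with denominators prime to $p_1\cdots p_J$. Let $\mathcal D_m$ be the set of sums of at most $m$ terms of the form
\[\gamma\,p_1^{-r_1}\cdots p_J^{-r_J}\qquad(\gamma\in\mathcal C,\ r_1,\ldots,r_J\in\Z_{\geq0}).\]

Suppose that a sequence in $\mathcal D_m$ converges, and that the power of some $p_j$ in its denominators is unbounded. Then its limit lies in $\mathcal D_{m-1}$. To see this, pass to a subsequence along which those powers tend to infinity, each $\gamma$ converges, and each exponent is constant or tends to infinity. Some exponent must tend to infinity, and the term containing it tends to zero.

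By Lemmas \ref{lem:dichotomy} and \ref{lem:notdihedral}, and the decomposition of $G(n)$ as a fiber product, we have $\ell(n)\in\mathcal D_J$ whenever $n_J$ is large in terms of $n_1,\ldots,n_{J-1}$. Letting $n_J\to\infty$ gives
\[\ell(n_1,\ldots,n_{J-1},\infty)\in\mathcal D_{J-1}\qquad\text{for all }n_1,\ldots,n_{J-1}\in\mathcal N.\]
Now let $n_{J-1},\ldots,n_1$ tend to infinity in turn. We obtain $\ell(\infty,\ldots,\infty)\in\mathcal D_0=\{0\}$, whereas $\ell(\infty,\ldots,\infty)>a>0$. This contradiction shows that some $\ell(n)$ is a limit point of $S_k$ outside $S_k$, and completes the proof of Theorem \ref{thm:main}.

\section{Order Type}
Let $X$ be the closure of $S_k$, and write $X^\kappa$ for its derived set of ordinal order $\kappa$. The set $X$ is closed under multiplication. By Theorem \ref{thm:main}, it is countable and is well-ordered by the opposite ordering. Section 5 of \cite{eberhard} shows that, for any such infinite closed subset of $[0,1]$, there is an ordinal $\rho$ with $X^{\omega^\rho}=\{0\}$, and that $X$ then has order type $\omega^{\omega^\rho}+1$.

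\begin{proof}[Proof of Theorem \ref{thm:order}]
By Lemma \ref{lem:example}, the set $X$ contains
\[a+b\prod_{j=1}^m\left(\frac13+\frac2{3^{2n_j+1}}\right)\]
for all positive integers $m,n_1,\ldots,n_m$. Letting the $n_j$ tend to infinity one at a time shows that $a+3^{-m}b\in X^m$. Hence $a\in X^\omega$. Since $a>0$, this forces $\rho\geq2$. The isolated points of $X$ have order type $\omega^{\omega^\rho}$, and they all lie in $S_k$.
\end{proof}

\end{document}
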